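\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{defn}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}

\newcommand{\pr}{\noindent{\bf Proof}. }
\newcommand{\res}{\noindent{\bf Remarks}. }
\newcommand{\al}{\alpha}
\newcommand{\De}{\Delta}
\newcommand{\de}{\delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\ka}{\kappa}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\ep}{\epsilon}
\newcommand{\si}{\sigma}
\newcommand{\vp}{\varphi}
\newcommand{\cB}{{\cal B}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cV}{{\cal V}}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbE}{{\mathbb{E}}}
\newcommand{\bbH}{{\mathbb{H}}}
\newcommand{\bp}{{\bf p}}
\newcommand{\tr}{{\rm tr}\,}
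\newcommand{\spec}{{\rm spec}\,}
\newcommand{\av}[1]{\langle #1 \rangle}

\begin{document}

\title{The ground state energy of many bosons with point interactions in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the ground state energy of $N$ bosons in the plane with renormalized
delta function interactions, up to a factor which tends to one. It is
$E_N=E_2\exp(8\pi N/a_*+c_1+\cO(N^{-1/100}))$, where $a_*$ is the sharp
Gagliardo-Nirenberg constant and $c_1$ is given by a renormalized Bogoliubov
energy. In particular $E_{N+1}/E_N$ converges to $e^{8\pi/a_*}\approx 8.567$,
as predicted by Hammer and Son.
\end{abstract}

\section{Introduction}

A system of $N$ bosons of unit mass in $\bbR^2$ with zero range attraction has
the formal Hamiltonian
\begin{equation}
H=-\frac12\sum_{i=1}^N\De_i-g\sum_{i<j}\de(x_i-x_j)
\end{equation}
on the symmetric subspace $\cH_N$ of $L^2(\bbR^{2N})$. Renormalization trades
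$g$ for the two particle energy $E_2=-\mu^2$ and produces a self-adjoint
operator $H(\mu)$. Our question is how $E_N=\inf\spec H(\mu)$ behaves for large
$N$.

The operator was constructed by Dell'Antonio, Figari and Teta \cite{DFT94} and
by Dimock and Rajeev \cite{DR04}, whose version we use. The main theorem of
\cite{DR04} gives the bound $\log(E_N/E_2)\le \cO(N^2)$. Mean field theory
suggests growth of order $N$ instead \cite{Raj99}. Hammer and Son \cite{HS04}
made the sharper prediction that $E_{N+1}/E_N\to e^{8\pi/a_*}$, where
$a_*\approx 11.70$ is the squared norm of the Townes soliton. Petrov
\cite{Pet24} went one order further with a formal Bogoliubov calculation. He
found that $\log(E_N/E_2)-8\pi N/a_*$ should have a limit, numerically
$-1.91(1)$.

The leading order was settled recently. Li and Wang \cite{LW26}, using also a
moment bound of Ganguly and Nam \cite{GN25}, placed $\log(E_N/E_2)$ between
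$cN$ and $CN\log N$. Frank and Seiringer \cite{FS26} proved that it is
$8\pi N/a_*+o(N)$. This still leaves a factor $e^{o(N)}$ in the energy, so it
does not decide whether the ratio $E_{N+1}/E_N$ converges.

Here we remove that factor. The main result, theorem \ref{main}, is
\begin{equation}
\log\frac{E_N}{E_2}=\frac{8\pi}{a_*}N+c_1+\cO(N^{-1/100})
\end{equation}
with $c_1$ expressed by the ground state energy of a quadratic Hamiltonian. The
Hammer-Son limit follows.

The difficulty is that the mean field energy vanishes at every position and
every scale of the soliton. Thus the whole binding energy is of Bogoliubov
order, and the quadratic Hamiltonian has three zero modes as well as an
ultraviolet divergence. Zero modes due to translations were treated by Brooks
and Seiringer \cite{BS22}, for a fixed interaction in the mean field limit. We
proceed differently. After a reduction to a cutoff $\La=\exp(N^{1/100})$ we
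condition on the positions of $o(N)$ particles. This preserves the energy per
particle exactly. One conditioning produces a condensate and a second one pins
the zero modes. The use of conditioning to remove correlations comes from the
de Finetti theorem of Brand\~ao and Harrow \cite{BH17}, which was applied to the
attractive planar gas in \cite{NR20}, \cite{JV26}. We use instead a direct
martingale estimate which needs neither a trap nor a known length scale.

Throughout $\de=1/100$ and $N$ is sufficiently large. The letters $c,C$ denote
positive absolute constants, and $\av{\cdot}$ is the expectation in a normalized
state. We write $p^2=-\De$ and $T=\sum_i p_i^2$. The Fourier transform is
unitary.

\section{One soliton}

\subsection{mean field}

Let $Q$ be the positive radial solution of $-\De Q+Q=Q^3$. Put $a_*=\|Q\|_2^2$
and $u=Q/\sqrt{a_*}$. The facts we need about $Q$ are quoted in the Appendix.
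For normalized $f$ the functional
\begin{equation}
\cE(f)=\|\nabla f\|^2-\frac{a_*}{2}\|f\|_4^4
\end{equation}
is non-negative. It vanishes on the \textit{solitons}
$u_{\tau,y}(x)=\sqrt\tau\,u(\sqrt\tau(x-y))$. To work \textit{in the frame} of
$u_{\tau,y}$ means to apply the translation and dilation which take it to $u$.

Let $\Pi$ be the projection onto $u^\perp$ and define
\begin{equation}
L_-=p^2+1-Q^2\qquad L_+=p^2+1-3Q^2
\end{equation}
The tangent vectors to the family of solitons are $z_1=\partial_1u$,
$z_2=\partial_2u$ and $z_3=u+x\cdot\nabla u$. Since $u$ minimizes $\cE$ the form
$L_+$ is non-negative on $u^\perp$. Since $L_+z_3=-2u$ its null space there is
spanned by the $z_j$. We fix the test functions
\begin{equation}
f_j=uz_j\qquad g_j=\Pi(f_ju)\qquad j=1,2,3
\end{equation}
The matrix $(g_j,z_l)=\int u^2z_jz_l$ is invertible. Hence as forms on
$u^\perp$, for $0<\ep\le1$,
\begin{equation}\label{gap}
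L_-\ge c(p^2+1)\qquad L_++\sum_j|g_j\rangle\langle g_j|\ge c(p^2+1)\qquad
L_++\ep\ge c\ep(p^2+1)
\end{equation}
Indeed the first two operators are non-negative, have no null space, and have
essential spectrum $[1,\infty)$. So they have a gap, and we combine the gap with
$L_\pm\ge p^2+1-C$.

The next lemma is a known type of stability estimate (compare \cite{CFL14}).

\begin{lem}\label{stable}
Let $f\ge0$ be normalized and $\cE(f)\le\ep\|\nabla f\|^2$ with $\ep$
sufficiently small. Then in the frame of some soliton
$\|f-u\|_{H^1}^2\le C\ep$.
\end{lem}

\pr By compactness $f$ is close to $u$ in $H^1$ in some frame. By the implicit
function theorem a small change of frame makes $d=f-u$ orthogonal to the $g_j$.
Normalization gives $(u,d)=-\|d\|^2/2$. Expanding $\cE(f)+\|f\|^2$ around $u$ and
using (\ref{gap}) we get
\[
\cE(f)=(\Pi d,L_+\Pi d)+\cO(\|d\|_{H^1}^3)\ge c\|d\|_{H^1}^2
\]
which is the claim.

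\subsection{fluctuations}

For $\La\ge2$ we use the Gaussian cutoff
\begin{equation}
\rho_\La(q)=e^{-q^2/\La^2}\qquad w_\La(x)=\frac{\La^2}{4\pi}e^{-\La^2x^2/4}
\qquad l(\La)=\log\La^2-\gamma
\end{equation}
Here $\int w_\La(x) e^{-iqx}dx=\rho_\La(q)$ and $\gamma$ is Euler's constant.
Uniformly in $t>0$
\begin{equation}\label{D}
D_\La(t)\equiv\frac1{(2\pi)^2}\int\frac{\rho_\La(q)^2\,dq}{t+2q^2}
=\frac1{8\pi}\int_0^\infty\frac{e^{-s/\La^2}ds}{t+s}
=\frac{l(\La)-\log t}{8\pi}+\cO\Big(\frac{\sqrt t}{\La}\Big)
\end{equation}
Let $\vp_\La$ be the operator with kernel $Q^2(\frac{x+y}2)w_\La(x-y)$. In
momentum space this kernel is
$(2\pi)^{-1}\widehat{Q^2}(p_1+p_2)\rho_\La(\frac{p_1-p_2}2)$. Therefore
\begin{equation}\label{phi}
\|\vp_\La\|\le C\qquad \|(\vp_\La-Q^2)f\|\le C\La^{-1}\|f\|_{H^1}\qquad
\|\vp_\La(p^2+1)^{-1/2}\|_{HS}^2\le C\log\La
\end{equation}

On the Fock space over $u^\perp$ we have creation and annihilation operators
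$b^*,b$, the number operator $\cN$, and $\cK=d\Ga(\Pi(p^2+1)\Pi)$. For a real
symmetric kernel $\vp$ put
$\cP(\vp)=\frac12\int\vp(x,y)(b_x^*b_y^*+b_xb_y)\,dxdy$.

\begin{defn}
With $h=\Pi(p^2+1-2Q^2)\Pi$ the Bogoliubov Hamiltonian and its renormalized
energy are
\begin{equation}
\bbH_\La=d\Ga(h)-\cP(\Pi\vp_\La\Pi)\qquad
\om(\ep,\La)=\inf\spec(\bbH_\La+\ep\cN)+\frac{a_*}{8\pi}l(\La)
\end{equation}
\end{defn}

\begin{lem}\label{quad} There is a constant $r_0>0$ such that the following hold.
\begin{enumerate}
\item If $\tilde g_j\in u^\perp$ are real, $\|\tilde g_j-g_j\|\le r_0$, and
$\La\ge C$, then
\begin{equation}\label{coer1}
\bbH_\La+\sum_j(b(\tilde g_j)+b^*(\tilde g_j))^2\ge c\cK-C\log\La
\end{equation}
\item If $0<\ep\le1$ and $\La\ge C/\ep$ then
\begin{equation}\label{coer2}
\bbH_\La+\ep\cN\ge c\ep\cK-C\log\La
\end{equation}
\item The non-decreasing function $\om(\ep)=\limsup_{\La\to\infty}\om(\ep,\La)$
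satisfies $-C\log(2/\ep)\le\om(\ep)\le C$ on $(0,1]$. For $\ep\le1/2$ and
$\La\ge C/\ep$
\begin{equation}\label{omega}
\om(\ep/2)-C/\La\le\om(\ep,\La)\le\om(2\ep)+C/\La
\end{equation}
\end{enumerate}
\end{lem}

\pr We use the following bound from \cite{NNS16}. If $\tilde h>0$ and
$\tilde\vp$ are real symmetric and $\tilde h\pm\tilde\vp\ge0$, then
\begin{equation}\label{nns}
d\Ga(\tilde h)-\cP(\tilde\vp)\ge-\tfrac12\tr(\tilde\vp\tilde h^{-1}\tilde\vp)
\end{equation}
To see it expand $\sum_i c_i^*c_i\ge0$, where
$c_i=b(\tilde h^{1/2}e_i)-b^*(\tilde\vp\tilde h^{-1/2}e_i)$ and $e_i$ is a real
orthonormal basis, and use $\tilde\vp\tilde h^{-1}\tilde\vp\le\tilde h$.

For the first part let $\Theta=\sum_j|\tilde g_j\rangle\langle\tilde g_j|$. The
sum of squares is $2d\Ga(\Theta)+2\cP(\Theta)+\tr\Theta$. On $u^\perp$ take
$\tilde h=h+2\Theta-c(p^2+1)$ and $\tilde\vp=\Pi\vp_\La\Pi-2\Theta$. Then
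\[
\begin{split}
\tilde h-\tilde\vp&=L_++4\Theta-c(p^2+1)+(Q^2-\vp_\La)\\
\tilde h+\tilde\vp&=L_--c(p^2+1)-(Q^2-\vp_\La)
\end{split}
\]
By (\ref{gap}) and (\ref{phi}) both are at least $c'(p^2+1)$ when
$c,r_0,\La^{-1}$ are small. The trace in (\ref{nns}) is then $\cO(\log\La)$ by
(\ref{phi}). The second part is the same with
$\tilde h=h+\ep-c\ep(p^2+1)$ and $\Theta=0$. Here $\tilde h\ge c'(p^2+1)$
uniformly in $\ep$, because $h\ge L_-/2$.

For the third part we compare two cutoffs $\La'\ge\La$. Adjoin $u$ as an
uncoupled mode of energy $1+\ep$, which does not change the infimum. We are then
on the Fock space over $L^2(\bbR^2)$, with one particle operator $p^2+1+h'$ and
$\|h'\|\le C$. Put $\vp_s=(1-s)\vp_\La+s\vp_{\La'}$ and define the kernel
\[
\eta=(p_1^2+p_2^2+2)^{-1}(\vp_{\La'}-\vp_\La)
\]
Since $|\rho_{\La'}-\rho_\La|\le\min(1,q^2/\La^2)$ we have
$\|\eta\|_{HS}\le C/\La$. The operator $\cB=\frac12\int\eta\,(b^*b^*-bb)$
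satisfies
\[
[d\Ga(h'),\cB]=\cP(h'\eta+\eta h')\qquad
[\cP(\vp),\cB]=d\Ga(\vp\eta+\eta\vp)+\tr(\vp\eta)
\]
and likewise $[d\Ga(p^2+1),\cB]=\cP(\vp_{\La'}-\vp_\La)$.

Now differentiate
\[
e^{-s\cB}\big(d\Ga(p^2+1+h')-\cP(\Pi\vp_s\Pi)\big)e^{s\cB}
\]
The term $\cP(\vp_{\La'}-\vp_\La)$ cancels the derivative of the kernel, except
for a kernel of rank two which has norm $\cO(\La^{-1})$ by (\ref{phi}). So the
derivative is $-\tr(\vp_s\eta)$ plus a form bounded by $C\La^{-1}(\cN+1)$. Here
we use that conjugation by $e^{s\cB}$ increases $\cN+1$ by at most a constant
factor. Also $\int_0^1\tr(\vp_s\eta)ds=\beta(\La')-\beta(\La)$, where by
(\ref{D})
\[
\beta(\La)=\frac12\int|\widehat{Q^2}(P)|^2D_\La(P^2/2+2)\,dP
=\frac{a_*}{8\pi}l(\La)+{\rm const}+\cO(\La^{-1})
\]
Integrating in $s$ gives
\[
\om(\ep-C/\La,\La)-C/\La\le\om(\ep,\La')\le\om(\ep+C/\La,\La)+C/\La
\]
Letting $\La'\to\infty$ yields (\ref{omega}). The upper bound on $\om(\ep)$ comes
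from the vacuum at a fixed $\La$, and the lower bound from (\ref{coer2}) at
$\La=C/\ep$. This completes the proof.
\bigskip

By (\ref{omega}) the following two limits exist in $[-\infty,\infty)$ and agree.
We show in theorem \ref{main} that they are finite.

\begin{defn}
\begin{equation}\label{omB}
\om_B=\lim_{\ep\downarrow0}\om(\ep)=\lim_{\La\to\infty}\om(\La^{-1/2},\La)
\end{equation}
\end{defn}

\section{Many particles}

\subsection{scaling}

We recall the construction of \cite{DR04}. It uses the space
$L^2(\bbR^2)\otimes\cH_{N-2}$ of functions $\xi(P;p_3,\dots,p_N)$, where $P$ is
the total momentum of a colliding pair (the angel). For $\bp=(p_1,\dots,p_N)$
and a pair $\si=\{i,j\}$ write
$\xi_\si(\bp)=\xi(p_i+p_j;(p_m)_{m\notin\si})$. For $\ka>0$ define
\begin{equation}\label{K}
t_\ka=\ka+\frac{P^2}2+\sum_{i\ge3}p_i^2\qquad
(\xi,K_\ka\xi)=\frac1{(2\pi)^2}\sum_{\si\ne\{1,2\}}\int
\frac{\overline{\xi_{12}}\ \xi_\si}{\bp^2+\ka}\,d\bp
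\end{equation}
The kernel of $K_\ka$ is non-negative and $\|K_\ka\|\le CN^2$
(\cite{DR04}, lemma 7). We drop the subscript when $\ka=1$.

Let $R(E)$ and $R_0(E)$ be the resolvents of $H(\mu)$ and $T/2$. Theorem 3 of
\cite{DR04} states that for $E=-\ka/2$ sufficiently negative
\begin{equation}\label{krein}
R(E)=R_0(E)+R_0(E)B^*\Phi(E)^{-1}BR_0(E)\qquad
\Phi(E)=\frac1{4\pi}\log\frac{t_\ka}{2\mu^2}-2K_\ka
\end{equation}
Here $B$ turns a pair into an angel, and $BR_0(E)$ is bounded for all $E<0$.
Scaling momenta by $\sqrt\ka$ makes $4\pi\Phi(E)$ unitarily equivalent to
$\log(|E|/\mu^2)-A$, where
\begin{equation}
A=8\pi K-\log t
\end{equation}
Put $\lambda_N=\sup\spec A$. The next identity appears in \cite{LW26} and
\cite{FS26} for other constructions of the Hamiltonian. We check it for this
one.

\begin{lem}\label{scaling} $E_N=-\mu^2e^{\lambda_N}$.
\end{lem}

\pr Let $E_*=-\mu^2e^{\lambda_N}$. The right side of (\ref{krein}) is real
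analytic for $E<E_*$, so $E_N\ge E_*$.

For the converse, lemmas 3--5 of \cite{DR04} give, with their cutoff in place,
$\Phi^{-1}=g+g^2BRB^*$ and $gRB^*=R_0B^*\Phi^{-1}$. Put
$J=R_0(E')B^*\Phi(E')^{-1}$. The resolvent identity then gives
\[
\Phi(E)^{-1}-\Phi(E')^{-1}=(E-E')J^*\big(1+(E-E')R(E)\big)J
\]
For $E,E'$ sufficiently negative all the factors converge strongly as the cutoff
is removed. By analyticity the limiting identity holds for all $E<E_*$. The left
side is unbounded as $E\uparrow E_*$, hence so is $R(E)$, and $E_N\le E_*$.

\subsection{cutoffs}

From now on $B_\La$ denotes the operator with the Gaussian cutoff,
\begin{equation}
(B_\La\psi)(P;p_3,\dots,p_N)=\frac1{2\pi}\binom N2^{1/2}\int\rho_\La(q)\,
\psi(\tfrac P2+q,\tfrac P2-q,p_3,\dots,p_N)\,dq
\end{equation}
Then $V_\La\equiv B_\La^*B_\La=\sum_{i<j}v_{ij}$, where in position space
\begin{equation}
(\psi,v\psi)=\int dx\,\Big|\int w_\La(r)\psi(x+\tfrac r2,x-\tfrac r2)\,dr\Big|^2
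\end{equation}
In the frame of $u_{\tau,y}$ the operators $T$ and $V_\La$ become $\tau T$ and
$\tau V_{\La/\sqrt\tau}$.

For $\La^{-1}\le\ka\le1$ we have
\begin{equation}\label{sob}
\|w_\La*|f|^2\|_\infty\le C\log\La\,(\|\nabla f\|^2+\ka\|f\|^2)
\end{equation}
This follows from H\"older's inequality and the Sobolev inequality
$\|f\|_{2s}^2\le Cs\ka^{-1/s}(\|\nabla f\|^2+\ka\|f\|^2)$ with $s=2+\log\La$.
Together with the Schwarz inequality it gives
\begin{equation}\label{vbound}
0\le v_{12}\le w_\La(x_1-x_2)\le C\log\La\,(p_1^2+\ka)
\end{equation}

\begin{lem}\label{compare}
If $\La\ge N^3$ and $\xi$ is normalized and supported in $t\le\La$, then
\begin{equation}
(\xi,A\xi)=8\pi\,(\xi,B_\La(T+1)^{-1}B_\La^*\xi)-l(\La)+\cO(N^{-1})
\end{equation}
\end{lem}

\pr The operator $B_\La(T+1)^{-1}B_\La^*$ is $D_\La(t)$ plus the operator $K$
with two extra factors $\rho_\La$ in the integrand. Suppose
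$\overline{\xi_{12}}\xi_\si\ne0$. Then $p_3,\dots,p_N$, the sum $p_1+p_2$, and
one of $p_1,p_2$ are $\cO(\sqrt\La)$. Hence all the momenta are, and the extra
factors are $1+\cO(\La^{-1})$. By (\ref{D}) the total error is
$\cO(N^2\La^{-1}+\La^{-1/2})$.
\bigskip

Next we show that the restriction on the support costs little. Frank and
Seiringer \cite{FS26} localize in $\log t$, with an error $o(N)$. To get an error
$o(1)$ we localize in a quantity which reacts less to a few fast particles.

\begin{lem}\label{local}
Let $\La=\exp(N^\de)$. Then $\lambda_N\le\sup(\xi,A\xi)+CN^{-\de}$, where the
supremum is over normalized $\xi$ supported in $t\le\La$.
\end{lem}

\pr It suffices to bound $(\xi,A\xi)$ for normalized $\xi\ge0$. Define
\[
\Sigma=1+|P|^{1/2}+\sum_{i\ge3}|p_i|^{1/2}\qquad\text{so that}\qquad
t^{1/4}\le\Sigma\le2Nt^{1/4}
\]
Take a smooth $\chi\ge0$ supported in $[-1,1]$ with $\sum_j\chi(\cdot-j)^2=1$.
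Put $\chi_j=\chi(10N^{-\de}\log\Sigma-j)$. Then
\[
(\xi,A\xi)-\sum_j(\chi_j\xi,A\chi_j\xi)\le CN^{-2\de}\sum_{\si\ne\{1,2\}}\int
\frac{\xi_{12}\xi_\si}{\bp^2+1}\log^2\frac{\Sigma_\si}{\Sigma_{12}}\,d\bp
\]
With $y_{ij}=|p_i|^{1/2}|p_j|^{1/2}$ we use
$2\xi_{12}\xi_\si\le\xi_{12}^2y_\si/y_{12}+\xi_\si^2y_{12}/y_\si$. The two terms
contribute equally by a permutation of the variables. So the error is at most
$CN^{-2\de}\sup I$, where
\[
I=\int\frac{dq}{r^2}\sum_{\si\ne\{1,2\}}\frac{y_\si}{y_{12}}
\log^2\frac{\Sigma_\si}{\Sigma_{12}}\qquad r^2=\bp^2+1=t+2q^2
\]
Here $p_{1},p_2=P/2\pm q$, and $P,p_3,\dots,p_N$ are fixed.

Let $m=\min(|p_1|,|p_2|)$ and $x=r^{1/2}/\Sigma_{12}$. We have
$|\Sigma_\si-\Sigma_{12}|\le Cr^{1/2}$ and $\Sigma_\si\ge m^{1/2}$. For small
$x$ this gives $|\log(\Sigma_\si/\Sigma_{12})|\le Cx$. For $x\ge c$ it gives
$c(m/r)^{1/2}\le\Sigma_\si/\Sigma_{12}\le Cx$. In either case
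\[
|\log(\Sigma_\si/\Sigma_{12})|\le C\log(1+x)\log(2r/m)
\]
Also $y_{12}\ge m$ and
$\sum_{\si\neq\{1,2\}} y_\si\le\Sigma_{12}^2+2r^{1/2}\Sigma_{12}\le2r(1+x)x^{-2}$.
Hence
\[
I\le C\int\frac{dq}{rm}\,\frac{\log^2(2r/m)}{(1+x)^{1/2}}
\]
On $q^2\le4t$ the quantity $r$ is comparable to $\sqrt t$, and this region
contributes $\cO(1)$. On $q^2\ge4t$ both $r$ and $m$ are comparable to $|q|$ and
$x\ge cN^{-1}(q^2/t)^{1/4}$, so this region contributes $\cO(\log N)$. Thus the
localization error is $\cO(N^{-\de})$.

On the support of $\chi_j$ we have $t_0\le t\le t_0\La N^{-4}$ for some
$t_0\ge1$. Take $\ka=\max(1,t_0N^{-3})$. On this support, replacing $1$ by $\ka$
increases $t$ and the denominators in (\ref{K}) by a factor at most $1+N^{-3}$.
So it changes $(\chi_j\xi,A\chi_j\xi)$ by $\cO(N^{-1})\|\chi_j\xi\|^2$. Scaling
by $\sqrt\ka$ turns $8\pi K_\ka-\log t_\ka$ into $A-\log\ka\le A$. Since
$t_\ka/\ka\le\La$ on the support, the scaled function is supported in $t\le\La$.
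This completes the proof.
\bigskip

The last two lemmas give, for $\La=\exp(N^\de)$,
\begin{equation}\label{reduce}
\lambda_N\le8\pi\sup_{\psi\in\cH_N}\frac{(\psi,V_\La\psi)}{(\psi,(T+1)\psi)}
-l(\La)+CN^{-\de}
\end{equation}

\subsection{excitations}

Here we allow any particle number $n$. As in \cite{LNSS15} we identify $\cH_n$
with the subspace $\cN\le n$ of the Fock space over $u^\perp$. If $a_0$
annihilates a particle in the state $u$, then $a_0^*a_0=n_0\equiv n-\cN$ and
$a_0^*b(f)=\sqrt{n_0}\,b(f)$. Since $\|\nabla u\|=1$ and $\Pi p^2u=a_*\Pi u^3$,
\begin{equation}\label{T}
T=n_0+a_*\big(a_0^*b(\Pi u^3)+h.c.\big)+d\Ga(\Pi p^2\Pi)
\end{equation}
In particular $T\le C(n+\cK)$.

\begin{lem}\label{expand}
Let $\La\ge C$, $1\le M\le n/2$, and
$\max(\La^{-1},\sqrt{M\log\La/n})\le\theta\le1$. Then as forms on the subspace
$\cN\le M$
\begin{equation}
-C\theta(\cK+1)\le T-\frac{a_*}{n-1}V_\La-\bbH_\La\le C\theta(\cK+1)+Cn\La^{-2}
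\end{equation}
\end{lem}

\pr Define $(Sf)(x)=\int w_\La(r)u(x-\frac r2)f(x+\frac r2)\,dr$ and $U=Su$. Then
$V_\La=\frac12\int Z(x)^*Z(x)\,dx$, where
\begin{equation}\label{Z}
Z(x)=U(x)a_0^2+2a_0(Sb)(x)+Z_2(x)\qquad
Z_2(x)=\int w_\La(r)\,b_{x+r/2}b_{x-r/2}\,dr
\end{equation}
The operator $S$ is bounded on $L^2$ and on $H^1$ uniformly in $\La$, and
$\|(S-u)f\|\le C\La^{-1}\|f\|_{H^1}$. Since $w_\La$ is even, Taylor's theorem
shows that $U-u^2$ and $S^*U-u^3$ are $\cO(\La^{-2})$ in each Schwartz norm. Put
$\al=1-\frac{a_*}2\|U\|^2$. By (\ref{vbound})
$\|U\|^2\le\int\rho_\La|\widehat{u^2}|^2$, and therefore
$c\La^{-2}\le\al\le C\La^{-2}$.

We sort the terms of $T-a_*(n-1)^{-1}V_\La$ by their degree in $b,b^*$. Degree
zero gives
\[
n_0-(1-\al)\frac{n_0(n_0-1)}{n-1}=\cN+n\al+\cO(\theta(\cN+1))
\]
Degree one gives
\[
a_*a_0^*\Big(b(\Pi u^3)-\frac{n_0}{n-1}b(\Pi S^*U)\Big)+h.c.
\]
Its expectation is at most
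\[
C\big(\sqrt n\La^{-2}+n^{-1/2}\av{(\cN+1)^2}^{1/2}\big)\av{\cN}^{1/2}
\le C\theta\av{\cN+1}+Cn\La^{-3}
\]
in absolute value. For $\La\ge C$ the last term is smaller than $n\al$.

The number conserving terms of degree two are
\[
d\Ga(\Pi p^2\Pi)-\frac{2a_*n_0}{n-1}d\Ga(\Pi S^*S\Pi)=d\Ga(h)-\cN+\cO(\theta\cK)
\]
The remaining terms of degree two are
$-\frac12(n-1)^{-1}a_0^{*2}\int\tilde\vp\,bb+h.c.$, with kernel
$\tilde\vp(x,y)=a_*U(\frac{x+y}2)w_\La(x-y)$. For any kernel the Schwarz
inequality gives
\begin{equation}\label{pair}
\Big|\Big(\Psi',\int\vp\,bb\,\Psi\Big)\Big|\le\|\vp(p^2+1)^{-1/2}\|_{HS}\,
\|(\cN+1)^{1/2}\Psi'\|\,\|\cK^{1/2}\Psi\|
\end{equation}
The factor $a_0^{*2}/(n-1)$ acts as $1+\cO(M/n)$. Hence these terms differ from
$-\cP(\Pi\vp_\La\Pi)$ by at most $C(M/n+\La^{-2})\sqrt{\log\La}\,(\cK+1)$, which
is $\cO(\theta(\cK+1))$.

Finally (\ref{vbound}) gives
\begin{equation}\label{quartic}
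\int Z_2(x)^*Z_2(x)\,dx\le C\log\La\ \cN\cK
\end{equation}
So the term of degree four is $\cO(\theta^2\cK)$. By the Schwarz inequality the
terms of degree three have expectation at most
$Cn^{-1/2}\av{\cN}^{1/2}(M\log\La\,\av{\cK})^{1/2}\le C\theta\av{\cK}$. This
completes the proof.
\bigskip

We need two more facts. The first relates the zero modes to functions of the
positions. For a real function $f$ with $\|f\|_\infty\le C$, and $g=\Pi(fu)$,
\begin{equation}
G(f)\equiv\sum_{i=1}^n\big(f(x_i)-(u,fu)\big)
=a_0^*b(g)+b^*(g)a_0+d\Ga\big(\Pi(f-(u,fu))\Pi\big)
\end{equation}
It follows that
\begin{equation}\label{G1}
G(f)^2\le Cn(\cN+1)
\end{equation}
It also follows that as forms on $\cN\le M$
\begin{equation}\label{G2}
(b(g)+b^*(g))^2\le\frac2nG(f)^2+\frac{CM}n(\cN+1)
\end{equation}

The second is localization in $\cN$ (see \cite{LNSS15}). Let $\chi_1,\chi_2$ be
fixed smooth functions of $\cN/M$ with $\chi_1^2+\chi_2^2=1$, where $\chi_1=1$
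for $\cN\le M/2$ and $\chi_1=0$ for $\cN\ge M$. Suppose that the form $W$ changes
$\cN$ by at most two, and that $\pm W\le Y$ with $Y$ commuting with $\cN$. Then
\begin{equation}\label{ims}
\pm(W-\chi_1W\chi_1-\chi_2W\chi_2)\le CM^{-2}Y
\end{equation}
Indeed the block of the left side between $\cN=i$ and $\cN=j$ is that of $W$
times $\frac12\sum_s(\chi_s(i)-\chi_s(j))^2$.

\subsection{conditioning}

In this section and the next we fix
\begin{equation}
\La=\exp(N^\de)\qquad k=\lceil N^{1-2\de}\rceil
\end{equation}
and all particle numbers lie in $[N-18k,N]$. For a normalized
$\psi\in\cH_n\cap H^1$ let $\nu$ be the probability density of one particle, and
define
\begin{equation}
\cT(\psi)=\av{p_1^2}+\frac1N\qquad\cV(\psi)=\frac{a_*}2\av{v_{12}}\qquad
\cD(\psi)=\cT(\psi)-\frac{a_*}2\int\nu\,(w_\La*\nu)
\end{equation}
Let $m_n=\sup\cV/\cT$ over such $\psi$. Then $m_n\le CN^\de$ by (\ref{vbound}),
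and the supremum in (\ref{reduce}) is $(N-1)m_N/a_*$.

Let $(X_1,\dots,X_n)$ be random with density $|\psi|^2$. Let
$\psi_j\in\cH_{n-j}$ be the function $\psi(X_1,\dots,X_j,\cdot)$, normalized. By
symmetry an operator on one or two particles may be taken to act on the last
ones. Hence
\begin{equation}\label{free}
\bbE\,\cT(\psi_j)=\cT(\psi)\qquad\bbE\,\cV(\psi_j)=\cV(\psi)
\end{equation}
In particular $m_n$ is non-increasing in $n$.

With $f=\sqrt\nu$ we can write
\begin{equation}\label{four}
\cD(\psi)=\frac1N+\big(\av{p_1^2}-\|\nabla f\|^2\big)+\cE(f)
+\frac{a_*}2\int(1-\rho_\La)|\hat\nu|^2
\end{equation}
All four terms are non-negative, the second by the Schwarz inequality (this is
the Hoffmann-Ostenhof inequality).

\begin{lem}\label{mart}
If $\cV(\psi)\ge\cT(\psi)$ then there is a $j<k$ such that
\begin{equation}
\bbE\,\cD(\psi_j)\le CN^{-1/2+5\de/2}\,\cT(\psi)
\end{equation}
\end{lem}

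\pr Write $L=\log\La=N^\de$ and introduce the Hilbert norm
\[
\|\nu\|_*^2=\int\rho_\La(p)(p^2+N^{-1})|\hat\nu(p)|^2dp
\]
The Schwarz inequality gives $\|w_\La*\nu\|_\infty\le C\sqrt L\|\nu\|_*$, also
for signed $\nu$. A probability density has $\|\nu\|_*\le C\La^2$.

If $\nu=f^2$ is the density of a state $\psi$ then
\begin{equation}\label{star}
\|\nu\|_*\le C\sqrt L\,\cT(\psi)
\end{equation}
To see this let $\tilde w=w_{\sqrt2\La}$, so that
$\|\nu\|_*^2\le\|\tilde w*\nabla\nu\|^2+N^{-1}\|\nu\|^2$. We have
$|\tilde w*\nabla\nu|^2\le4(\tilde w*f^2)(\tilde w*|\nabla f|^2)$. By (\ref{sob})
the first term is therefore at most $CL\cT^2$. The second is at most $C\cT^2$
because $\cE(f)\ge0$.

The density $\nu_j$ of $\psi_j$ is the conditional density of $X_n$ given
$X_1,\dots,X_j$. So it is a martingale, bounded in $\|\cdot\|_*$. Consider the
functions
\[
s(\nu)=(N^{-2}+\|\nu\|_*^2)^{1/2}\qquad\phi=s\log(Ns)
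\]
The Hessian of $s$ is $s^{-1}(1-s^{-2}\nu\otimes\nu)\ge0$. As a function of $s$
we have $\phi'\ge1$ and $\phi''=1/s$. So the Hessian of $\phi$ is at least $1/s$.
On probability densities $0\le\phi\le CLs$. Put $s_j=s(\nu_j)$. By (\ref{free})
and (\ref{star}) $\bbE s_j\le C\sqrt L\,\cT(\psi)$. Taylor's theorem, the
convexity of $s$, and the martingale property give
\[
\sum_{j<k}\bbE\,\frac{\|\nu_{j+1}-\nu_j\|_*^2}{s_j+s_{j+1}}\le2\,\bbE\,\phi(\nu_k)
\le CL^{3/2}\cT(\psi)
\]
Choose the smallest term. By the Schwarz inequality
$\bbE\|\nu_{j+1}-\nu_j\|_*\le CLk^{-1/2}\cT(\psi)$. Therefore
\[
\begin{split}
\av{v_{12}}&\le\bbE\,w_\La(X_{j+1}-X_n)=\bbE\,(w_\La*\nu_{j+1})(X_{j+1})\\
&\le\bbE\,(w_\La*\nu_j)(X_{j+1})+CL^{3/2}k^{-1/2}\cT(\psi)
\end{split}
\]
The last expectation is $\bbE\int\nu_j(w_\La*\nu_j)$. The lemma follows from
(\ref{free}) and $\cV\ge\cT$.

\begin{lem}\label{condense}
If $\cD(\psi)\le N^{-1/4}\cT(\psi)$ then there is a soliton $u_{\tau,y}$ with
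\begin{equation}
\tau/2\le\cT(\psi)\le2\tau\qquad cN^{-3/4}\le\tau\le CN^{-1/4}\La^2
\end{equation}
in whose frame $\av{\cK}\le CN^{3/4}$.
\end{lem}

\pr Each term in (\ref{four}) is at most $N^{-1/4}\cT$. So $\cT\ge N^{-3/4}$ and
$\|\nabla f\|^2\ge(1-2N^{-1/4})\cT$, and lemma \ref{stable} applies to $f$. It
gives a soliton with $\tau/\cT=1+o(1)$ in whose frame
$\|f-u\|^2_{H^1}\le CN^{-1/4}$. In this frame, since $L_-u=0$, the expectation of
$L_-$ for one particle is
\[
\av{p_1^2}-\|\nabla f\|^2+(f-u,L_-(f-u))\le CN^{-1/4}
\]
By (\ref{gap}) this bounds $\av{\cK}$.

Also $\|\nu-u^2\|^2\le CN^{-1/4}$. So the last term in (\ref{four}) gives
\[
\int(1-\rho_{\La/\sqrt\tau})|\widehat{u^2}|^2\le CN^{-1/4}
\]
The left side is at least $c\min(1,\tau/\La^2)$, which gives the upper bound on
$\tau$.

\subsection{lower bound}

Put $\om_1=\om(N^{-3\de})$, which is $\cO(\log N)$. The value we expect for $m_N$
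is
\begin{equation}\label{mstar}
m_*=1+\frac1N\Big(\frac{a_*}{8\pi}\Big(l(\La)-\log\frac{8\pi}{a_*}-1\Big)-\om_1\Big)
\end{equation}
It satisfies $0\le m_*-1\le CN^{\de-1}$. Define
\begin{equation}
F(\psi)=\cV(\psi)-m_*\cT(\psi)\qquad d_n=\max(m_n-m_*,0)
\end{equation}
Then $F\le d_n\cT$ on $\cH_n$, and $d_n$ is non-increasing. We first improve this
bound near a soliton.

\begin{lem}\label{near}
Take a soliton with $N^{-1}\le\tau\le N^{-1/5}\La^2$. In its frame let
$G_j=G(\tilde f_j)$, where the $\tilde f_j$ are real and
$\|\tilde f_j-f_j\|_\infty\le r_0$. Then for every normalized
$\psi\in\cH_n\cap H^1$
\begin{equation}
\frac{F(\psi)}\tau\le CN^{-1-\de}+CN^{-2-3\de}\sum_j\av{G_j^2}
+C\big(N^{-2-\de}+N^{-7/8}d_n\big)\av{\cK}
\end{equation}
\end{lem}

\pr Let $\La'=\La/\sqrt\tau$. Then $\La'\ge N^{1/10}$ and
$\log\La'\le2N^\de$. In the frame of the soliton $nF/\tau$ is the expectation of
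\[
W=-\Big(T-\frac{a_*}{n-1}V_{\La'}\Big)-(m_*-1)T-\frac{m_*n}{N\tau}
\]
We take $M=N^{7/8}$ and first work on $\cN\le M$. Lemma \ref{expand} applies with
$\theta=CN^{-1/16+\de/2}$, which is less than $\ep\equiv2N^{-3\de}$. Let $Y$ be
the sum of squares in (\ref{coer1}) with $\tilde g_j=\Pi(\tilde f_ju)$. With
$\al=C_1\ep$ we have
\[
\bbH_{\La'}\ge(1-\al)(\bbH_{\La'}+\ep\cN)+\al(\bbH_{\La'}+Y)-\ep\cN-\al Y
\]
We bound the first term by (\ref{omega}), the second by (\ref{coer1}), and the
last by (\ref{G2}). For a large constant $C_1$ the term $c\al\cK$ from
(\ref{coer1}) absorbs $\ep\cN$, the multiple of $\cN$ from (\ref{G2}), and the
error $C\theta\cK$ of lemma \ref{expand}. The constant errors are
$\cO(\al\log\La'+\theta+1/\La')$. Thus
\[
T-\frac{a_*}{n-1}V_{\La'}\ge\om_1-\frac{a_*}{8\pi}(l(\La)-\log\tau)-CN^{-\de}
-C_2N^{-1-3\de}\sum_jG_j^2
\]
By (\ref{T}) we have $T\ge n-C\sqrt{nM}$, and so
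$(m_*-1)T\ge N(m_*-1)-CN^{-\de}$. Finally for every $\tau>0$
\[
-\frac{a_*}{8\pi}\log\tau-\frac n{N\tau}\le
-\frac{a_*}{8\pi}\Big(\log\frac{8\pi}{a_*}+1+\log\frac nN\Big)
\]
and $\log(n/N)=\cO(N^{-2\de})$. By the choice (\ref{mstar}) the main terms
cancel. We conclude that on $\cN\le M$
\[
W'\equiv W-C_2N^{-1-3\de}\sum_jG_j^2\le CN^{-\de}
\]

On all of $\cH_n$ we have $W'\le W\le d_n(T+n)\le Cd_n(N+\cK)$. On the range of
$\chi_2$ we have $N\le2N^{1/8}\cK$, and hence
$\chi_2W'\chi_2\le Cd_nN^{1/8}\cK$. By (\ref{vbound})
$\pm W'\le CN^\de(N+\cK)$. So the error in (\ref{ims}) is at most
$CN^{-\de}(1+\cK/N)$. Adding the three contributions and dividing by $n$
completes the proof.
\bigskip

In a condensed state $\av{G_j^2}$ need not be small enough for this to be useful.
A second conditioning makes it so.

\begin{lem}\label{pin}
If $\psi\in\cH_n$ and $\cD(\psi)\le N^{-1/4}\cT(\psi)$ then
\begin{equation}
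F(\psi)\le C\big(N^{-1-\de}+N^{-1/8}d_{n-k}\big)\cT(\psi)
\end{equation}
\end{lem}

\pr We use the frame of the soliton from lemma \ref{condense}. By (\ref{free})
$F(\psi)=\bbE F(\psi_k)$. Also $\bbE\av{\cK}_{\psi_k}\le CN^{3/4}$. Define
$\zeta\in\bbR^3$ by
\[
\zeta_j=\frac1k\sum_{i\le k}f_j(X_i)-(u,f_ju)
\]
Then (\ref{G1}), applied to the first $k$ particles, gives
$\bbE|\zeta|^2\le CN^{-1/4}$.

The map which sends a soliton $u'$ to the three numbers $(u',f_ju')$ has
invertible derivative at $u$, since the matrix $\int u^2z_jz_l$ is invertible. So
there is a small constant $r_1$ such that for $|\zeta|\le r_1$ we can find $u'$,
with parameters within $C|\zeta|$ of those of $u$, satisfying
\[
(u',f_ju')=\frac1k\sum_{i\le k}f_j(X_i)\qquad j=1,2,3
\]
Apply lemma \ref{near} to $\psi_k$ and $u'$. We take $\tilde f_j$ to be $f_j$ seen
in the frame of $u'$, which is allowed if $r_1$ is small. Then
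\[
G_j=\sum_{i>k}f_j(x_i)-\frac{n-k}k\sum_{i\le k}f_j(X_i)
\]
For exchangeable variables and $\sum_ic_i=0$ we have
$\bbE(\sum_ic_if(X_i))^2\le2\|f\|_\infty^2\sum_ic_i^2$. Therefore
\[
\bbE\av{G_j^2}_{\psi_k}\le CN^2/k\le CN^{1+2\de}
\]
The projections onto $u$ and $u'$ differ by $\cO(|\zeta|)$ as maps from $L^2$ to
$H^1$. So the operator $\cK$ in the frame of $u'$ is at most
$C\cK+CN|\zeta|^2$, and the mean of its expectation is $\cO(N^{3/4})$. Hence the
event $|\zeta|\le r_1$ contributes at most
$C\tau(N^{-1-\de}+N^{-1/8}d_{n-k})$ to $\bbE F(\psi_k)$.

The complementary event has probability $\cO(N^{-1/4})$. On it we use
\[
F(\psi_k)\le d_{n-k}\cT(\psi_k)\le C\tau d_{n-k}(1+\av{\cK}_{\psi_k}/N)
\]
which contributes at most $C\tau N^{-1/4}d_{n-k}$. Since $\tau\le2\cT(\psi)$ this
completes the proof.

\begin{lem}\label{lower}
\begin{equation}
\lambda_N\le\frac{8\pi}{a_*}\big(N-1-\om(N^{-3\de})\big)-\log\frac{8\pi}{a_*}-1
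+CN^{-\de}
\end{equation}
\end{lem}

\pr We claim that for $N-16k\le n\le N$
\begin{equation}\label{recur}
d_n\le CN^{-1-\de}+CN^{-1/8}d_{n-2k}
\end{equation}
We may assume $d_n>0$. Pick $\psi\in\cH_n$ with $F(\psi)\ge\frac12d_n\cT(\psi)$.
Then $\cV(\psi)\ge\cT(\psi)$, so we can take $j$ from lemma \ref{mart}. Call the
outcome bad if $\cD(\psi_j)>N^{-1/4}\cT(\psi_j)$. Then
\[
\bbE\big[\cT(\psi_j)1_{\rm bad}\big]\le N^{1/4}\,\bbE\,\cD(\psi_j)\le
N^{-1/8}\cT(\psi)
\]
In $F(\psi)=\bbE F(\psi_j)$ we use $F\le d_{n-2k}\cT$ for the bad outcomes and
lemma \ref{pin} for the others. This gives (\ref{recur}).

Now apply (\ref{recur}) nine times and use $d_{N-18k}\le CN^\de$. The result is
\[
d_N\le CN^{-1-\de}+CN^{-9/8+\de}\le CN^{-1-\de}
\]
By (\ref{reduce}) we have
$\lambda_N\le\frac{8\pi}{a_*}(N-1)(m_*+d_N)-l(\La)+CN^{-\de}$. Inserting
(\ref{mstar}) gives the lemma.

\subsection{trial state}

\begin{lem}\label{upper}
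\begin{equation}
\lambda_N\ge\frac{8\pi}{a_*}\big(N-1-\om(N^{-6\de})\big)-\log\frac{8\pi}{a_*}-1
-CN^{-\de}
\end{equation}
\end{lem}

\pr This time we take
\[
\La=N^3\qquad\tau=8\pi/a_*\qquad\La'=\La/\sqrt\tau\qquad
\ep=\tfrac12N^{-6\de}\qquad M=N^{1/2}
\]
and we put $\om_2=\om(N^{-6\de})$. Let $W\ge0$ be the operator
$\bbH_{\La'}+\ep\cN$ minus the bottom of its spectrum. By (\ref{coer2}) and the
vacuum state this bottom lies in $[-C\log N,0]$. So by (\ref{coer2}) any state
with $\av W\le1$ has $\av{\cK}\le CN^{7\de}$. By (\ref{pair})
$W\le C\log N\,(\cK+1)$.

Choose a normalized $\Om$ with $\av W\le N^{-1}$. Then
$\|\chi_2\Om\|^2\le CN^{7\de-1/2}$. Let $\psi$ be $\chi_1\Om$ normalized. By
(\ref{ims}) it has $\av W\le CN^{8\de-1}$. Since it lies in $\cN\le M$ we may
regard it as a state in $\cH_N$. Lemma \ref{expand} with
$\theta=CN^{-1/4}\sqrt{\log N}$, together with (\ref{omega}) and (\ref{T}), gives
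\[
\Big\langle T-\frac{a_*}{N-1}V_{\La'}\Big\rangle\le
\om_2-\frac{a_*}{8\pi}l(\La')+CN^{-\de}\qquad
\av T=N\big(1+\cO(N^{-1/3})\big)
\]
Now dilate $\psi$ so that the condensate is $u_{\tau,0}$. For the dilated state
\begin{equation}\label{ratio}
\frac{a_*}{N-1}\,\frac{\|B_\La\psi\|^2}{\av{T+1}}\ge1+\frac1N\Big(
\frac{a_*}{8\pi}(l(\La)-\log\tau)-\om_2-\frac1\tau\Big)-CN^{-1-\de}
\end{equation}

Let $\xi$ be the restriction of $B_\La\psi$ to $t\le\La$. To estimate what is
lost, split $B_\La\psi=2^{-1/2}Z\psi$ as in (\ref{Z}). By (\ref{quartic}) the part
coming from $Z_2$ has squared norm $\cO(N^{1/2+8\de})$. The other part $\xi'$
satisfies $\|t^{1/2}\xi'\|^2\le CN^2\av{T+1}\le CN^3$, because $S$ and $\Pi$ are
bounded on $H^1$. So its restriction to $t>\La$ has norm $\cO(1)$. Thus
$\|\xi\|^2\ge\|B_\La\psi\|^2-CN^{1/2+8\de}$, and (\ref{ratio}) holds with $\xi$ in
place of $B_\La\psi$.

Since $\|\xi\|^2=(B_\La^*\xi,\psi)$, the Schwarz inequality gives
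\[
\frac{(\xi,B_\La(T+1)^{-1}B_\La^*\xi)}{\|\xi\|^2}\ge\frac{\|\xi\|^2}{\av{T+1}}
\]
Combining this with lemma \ref{compare} and (\ref{ratio}) completes the proof.

\subsection{asymptotics}

We can now state the main result.

\begin{thm} { \ } \label{main}
\begin{enumerate}
\item The Bogoliubov energy $\om_B$ defined in (\ref{omB}) is finite.
\item As $N\to\infty$
\begin{equation}
E_N=-\mu^2\exp\Big(\frac{8\pi}{a_*}N+c_1+\cO(N^{-1/100})\Big)
\end{equation}
where
\begin{equation}\label{c1}
c_1=-\frac{8\pi}{a_*}(1+\om_B)-\log\frac{8\pi}{a_*}-1
\end{equation}
In particular $H(\mu)\ge-C\mu^2e^{8\pi N/a_*}$ for all $N\ge2$.
\item $E_{N+1}/E_N=e^{8\pi/a_*}+\cO(N^{-1/100})$.
\end{enumerate}
\end{thm}

\pr
\begin{enumerate}
\item Comparing lemmas \ref{lower} and \ref{upper} shows that for all large $N$
\[
0\le\om(N^{-3\de})-\om(N^{-6\de})\le CN^{-\de}
\]
Apply this with $N,N^2,N^4,\dots$ and add. The sum telescopes, and we get
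$\om(N^{-3\de})-\om_B\le CN^{-\de}$. So $\om_B$ is finite.

\item By the first part both $\om(N^{-3\de})$ and $\om(N^{-6\de})$ equal
$\om_B+\cO(N^{-\de})$. Lemmas \ref{lower} and \ref{upper} then give
$\lambda_N=8\pi N/a_*+c_1+\cO(N^{-\de})$. Now use lemma \ref{scaling}.

\item This follows from the second part.
\end{enumerate}
\bigskip

\res
\begin{enumerate}
\item Formula (\ref{c1}) is the counterpart for the Gaussian cutoff of Petrov's
formula for $c_1$ \cite{Pet24}. He uses a lattice of spacing $h$, and the two
expressions correspond formally if $l(\La)$ is replaced by $\log(64/h^2)$. His
value $c_1=-1.91(1)$ is numerical and we have not verified it.

\item There is no power of $N$ in front of the exponential. In particular the
prefactor $1/N$ in the mean field conjecture of \cite{Raj99}, as it is stated in
\cite{LW26}, does not occur.

\item The exponent $1/100$ is not meant to be sharp. Petrov conjectures that the
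next term is of order $N^{-1/2}$ and comes from the zero point motion of the scale
$\tau$. We do not prove this. Our second conditioning fixes the scale and so does
not see that motion.
\end{enumerate}

\subsection{extensions}

Dimock and Rajeev also construct a Hamiltonian $H^\#(\mu)$ which includes a
bounded pair potential $v^\#$ (\cite{DR04}, theorem 4). Let $E_N^\#$ be the bottom
of its spectrum.

\begin{thm}
Parts 2 and 3 of theorem \ref{main} hold for $H^\#(\mu)$ and $E_N^\#$ with the
same $c_1$. The constants in the bounds may now depend on $\|v^\#\|_\infty/\mu^2$.
\end{thm}

\pr Adding a fixed bounded operator commutes with strong resolvent limits. Hence
$H^\#(\mu)=H(\mu)+\sum_{i<j}v^\#(x_i-x_j)$, and
$|E_N^\#-E_N|\le N^2\|v^\#\|_\infty/2$. This is exponentially small compared with
$|E_N|$.

\appendix

\section{Gagliardo-Nirenberg Inequality}

We use the following standard results. The sharp inequality is due to Weinstein
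\cite{Wei83} and the uniqueness to Kwong \cite{Kwo89}. The compactness is an
instance of Lions' principle \cite{Lio84}; see also \cite{CFL14}. For the null
spaces see \cite{Wei85}, \cite{Kwo89}, \cite{CGNT07}.

\begin{thm}
The equation $-\De Q+Q=Q^3$ has a unique positive radial solution in
$H^1(\bbR^2)$. It is a Schwartz function, and
$a_*=\|Q\|_2^2=\|\nabla Q\|_2^2=\frac12\|Q\|_4^4$.
\begin{enumerate}
\item For all $f\in H^1(\bbR^2)$ we have
$\frac{a_*}2\|f\|_4^4\le\|\nabla f\|_2^2\|f\|_2^2$.
\item Suppose $f_n\ge0$, $\|f_n\|_2=\|\nabla f_n\|_2=1$, and
$\frac{a_*}2\|f_n\|_4^4\to1$. Then suitable translates of $f_n$ converge in $H^1$
to $Q/\sqrt{a_*}$.
\item $L_-$ is non-negative and its null space is spanned by $Q$. The null space
of $L_+$ is spanned by $\partial_1Q$ and $\partial_2Q$.
\end{enumerate}
\end{thm}

\end{document}
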